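\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\pa}{\psi_{\mathrm a}}
\newcommand{\uin}{u_{\mathrm{in}}}
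\newcommand{\Ec}{E_{\mathrm{cell}}}

\title[Generic failure of decay below the long-range threshold]
{Generic Failure of Decay Below the Long-Range Threshold
for One-Dimensional Nonlinear Schr\"odinger Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Small localized solutions of the focusing equation
\[
\ii\partial_tu=-\partial_x^2u-\abs u^{2+\delta}u
\]
decay at the linear rate, uniformly for small $\delta\geq0$. We prove that
small-data decay fails for every $-2<\delta<0$. There are smooth compactly
supported data, arbitrarily close to zero in the Schwartz topology, whose
solutions keep a fixed amount of mass in an interval of fixed length for all
large times. The data with this property form an open and dense subset of
$H^{0,1}(\R)$. The cubic power is therefore the exact threshold for
small-data decay, and below it modified scattering, with any phase
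correction, occurs only on a nowhere dense set. The proof constructs an
expanding semiclassical wave that breaks into a lattice of droplets of
negative energy. A controllability argument turns this wave into an exact
solution, and a convexity argument shows that the solution can never disperse.
\end{abstract}

\maketitle

\section{Introduction and history}

This paper concerns the focusing problem on the line,
\begin{equation}\label{eq:nls}
\begin{cases}
\ii\partial_tu=-\partial_x^2u-\abs u^{2+\delta}u,\\
u(0)=\uin,
\end{cases}
\end{equation}
in the subcubic range $-2<\delta<0$. The question is whether a sufficiently
small, smooth and localized datum must disperse.

At the cubic power it must. Small data in $H^{0,1}$ give solutions that decay
like $t^{-1/2}$ and scatter after a logarithmic phase correction; see
\cite{Ozawa,HN,IT}. Cho and Lee \cite{CL} recently showed that one smallness
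condition works for all $0\leq\delta\leq\delta_0$. They described the joint
limit $\delta\to0^+$, $t\to\infty$ through the nonlinear clock
\[
P_\delta(t)=\int_1^t\tau^{-1-\delta/2}\dd\tau .
\]
Their analysis reaches the long-range threshold from above and is the
starting point of the present work.

For $\delta<0$ the clock grows like a power of $t$, and ordinary scattering
is impossible \cite{Barab}. The available results construct solutions that
nevertheless decay at the linear rate. Hayashi--Kaikina--Naumkin \cite{HKN}
found modified asymptotics for a class of nonvanishing analytic data. Shen--Wu
\cite{SW} constructed modified wave operators in the whole subcubic range,
for either sign and for small nonvanishing analytic final states.
Kawamoto--Mizutani \cite{KM} removed analyticity and smallness for the
defocusing equation with $2+\delta>4/\sqrt7$. In a different direction,
Mart\'inez \cite{Martinez} proved that small odd solutions decay on fixed
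compact intervals.

The familiar obstruction to decay is the family of solitons
$\Lambda^{2/(2+\delta)}Q(\Lambda x)$. These become small in $H^{0,1}$ only if
$\delta<-2/3$, and for no $\delta$ do they become small in the Schwartz space
$\mathcal S$. In fact, for each $\delta$, the Gagliardo--Nirenberg and
uncertainty inequalities show that all nonzero data in some neighborhood of
zero in $\mathcal S$ have positive energy. One might therefore expect the
small-data theory to continue below the threshold, with a faster clock.

Theorems \ref{thm:small} and \ref{thm:generic} show that it does not. For
every $-2<\delta<0$, the data for which
\begin{equation}\label{eq:conc}
\liminf_{t\to\infty}\ \sup_{x_0\in\R}\int_{x_0-1}^{x_0+1}\abs{u(t,x)}^2\dd x>0
\end{equation}
accumulate at zero in $\mathcal S$, and they are open and dense in $H^{0,1}$.

The heuristic reason is modulational instability. A dispersing wave of size
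$\varepsilon t^{-1/2}$ is locally a plane wave, with growth rate
$\varepsilon^{2+\delta}t^{-1-\delta/2}$. Between times $t$ and $2t$, a
perturbation can thus gain a factor
\[
\exp\bigl(c\,\varepsilon^{2+\delta}(P_\delta(2t)-P_\delta(t))\bigr).
\]
This factor is close to one if $\delta\geq0$. If $\delta<0$, it eventually
exceeds every power of $t$. A perturbation that is negligible in all
polynomially weighted norms can then break up the wave.

\subsection{Analytic ingredients and organization}

The proof has three parts. First, at late times the equation is
semiclassical, and its formal limit is an elliptic Euler system with negative
pressure. We write down a solution of this system that starts as a uniform
expansion and separates into droplets. A quadrupole term gives each droplet
negative energy in its own frame. The hodograph description of such media by
multipole potentials is classical; see Trubnikov--Zhdanov \cite{TZ}.

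Second, we turn this flow into an exact solution. The Cauchy problem is
violently unstable here, and WKB expansions for focusing equations are usually
justified in analytic classes \cite{Gerard}. As in Grenier's instability
method \cite{Grenier}, we use an approximate solution of high order. We then
treat the initial datum as a control. A lower bound on the expansion rate of
the flow gives an observability inequality with only polynomial loss. This
step uses Lions' duality method \cite{Lions} and a compactness--uniqueness
argument of the kind in \cite{BLR}.

Third, we have no description of the solution after the droplets form, and
their number tends to infinity as the datum tends to zero. We prove a
criterion for \eqref{eq:conc} whose error is only linear in that number. It
uses virial weights whose corners are placed by an optimization, which forces
them into regions of low density. The weights are reminiscent of Graf's
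construction in $N$-body scattering \cite{Graf}, and the optimization is the
sup-convolution of viscosity theory. The same device shows that
\eqref{eq:conc} is stable under \emph{weak} convergence of the data. Density
then follows from Galilean invariance.

Sections \ref{sec:prelim} and \ref{sec:persist} contain the virial arguments.
Section \ref{sec:approx} constructs the approximate solution and Section
\ref{sec:exact} corrects it. The main theorems are deduced in Section
\ref{sec:proofs}.

\section{Main results}

\subsection{Notation and function spaces}

For an integer $s$, let $H^{0,s}$ and $\Sigma^s$ be the spaces with norms
$\norm{\langle x\rangle^sf}_{L^2}$ and
$\norm{(x^2-\partial_x^2)^{s/2}f}_{L^2}$. For $s\geq0$ one has
$\Sigma^s=H^s\cap H^{0,s}$, and these norms generate the topology of
$\mathcal S$. We write $\Sigma=\Sigma^1$ and
\[
q:=1+\delta/2\in(0,1).
\]
Problem \eqref{eq:nls} is globally well posed in $L^2$, and data in $\Sigma$
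give solutions in $C(\R;\Sigma)$ \cite{Cazenave}. Define
\[
\cN_\delta:=\Bigl\{\uin\in H^{0,1}:\
\liminf_{t\to\infty}\norm{u(t)}_{L^\infty}>0\Bigr\}.
\]

We mostly work with the semiclassical form
\begin{equation}\label{eq:h}
\ii h\psi_t+\tfrac{h^2}2\psi_{xx}+\abs\psi^{2q}\psi=0,\qquad 0<h\leq1 .
\end{equation}
For any $\Lambda>0$ and $t_0\in\R$, it is equivalent to \eqref{eq:nls} through
\begin{equation}\label{eq:scale}
u(t,x)=\Lambda^{1/q}\,\psi\bigl(t_0+h\Lambda^2t,\ h\Lambda x/\sqrt2\bigr).
\end{equation}

\subsection{Main physical-space theorems}

\begin{theorem}\label{thm:small}
Let $-2<\delta<0$. For every integer $s\geq1$ and every $\varepsilon>0$,
there is $\uin\in C_c^\infty(\R)$ with $\norm{\uin}_{\Sigma^s}<\varepsilon$
whose solution satisfies \eqref{eq:conc}.
\end{theorem}

\begin{theorem}\label{thm:generic}
Let $-2<\delta<0$. For every integer $s\geq1$, the set
$\cN_\delta\cap H^{0,s}$ is open and dense in $H^{0,s}$. Every solution with
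datum in $\cN_\delta$ satisfies \eqref{eq:conc}.
\end{theorem}

\subsection{Interpretation of the threshold}

By \cite[Proposition 3.4]{CL}, there are $\delta_0,\varepsilon_0>0$ such that
$\norm{u(t)}_{L^\infty}\leq Ct^{-1/2}$ for $t\geq1$ whenever
$0\leq\delta\leq\delta_0$ and $\norm{\uin}_{H^{0,1}}\leq\varepsilon_0$.

\begin{corollary}\label{cor}
{\rm(i)} Let $-2<\delta\leq\delta_0$. All solutions with data in some
neighborhood of zero in $\mathcal S$ tend to zero in $L^\infty$ if and only
if $\delta\geq0$.

{\rm(ii)} Let $-2<\delta<0$. The set of $\uin\in H^{0,1}$ for which
\begin{equation}\label{eq:ms}
u(t,x)=(2t)^{-1/2}\ee^{\ii\vartheta(t,x)}W(x/2t)+o_{L^2_x}(1),
\qquad t\to\infty,
\end{equation}
with some $W\in L^2$ and some real function $\vartheta$, is nowhere dense in
$H^{0,1}$.
\end{corollary}

In particular, no choice of phase makes the focusing modified wave operators
complete on any ball of $H^{0,1}$. We do not prove that the trapped mass
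converges to solitons. Nor do we prove density in $\Sigma^s$, since the
perturbations used for Theorem \ref{thm:generic} have large velocity.

\subsection{Persistence of concentration}

Fix an even $\eta_0\in C_c^\infty(\R)$, positive on $(-1,1)$ and zero
elsewhere, such that $\eta:=\eta_0^2$ has integral one. For a solution of
\eqref{eq:h} and $t>0$, put
\[
\rho=\abs\psi^2,\qquad \ell=\ell(t)=ht^{q/2},\qquad
\eta_\ell=\ell^{-1}\eta(\cdot/\ell),\qquad \rho^\ell=\eta_\ell*\rho .
\]
Given $T\geq1$ and an integer $K\geq1$, define the cuts $x_k=(k+\frac12)T$ for
$-K\leq k<K$, and set $x_{-K-1}=-\infty$, $x_K=\infty$. The cells are the
functions $\chi_k=\eta_{\ell(T)}*\mathbf 1_{(x_{k-1},x_k)}$, $\abs k\leq K$.
Their total energy, each measured in the frame of velocity $k$, is
\[
\Ec:=\sum_{\abs k\leq K}\int\chi_k
\Bigl(\frac12\abs{(h\partial_x-\ii k)\psi}^2-\frac{\rho^{1+q}}{1+q}\Bigr)
(T,x)\dd x .
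\]
We fix $A=48$ and use the conditions
\begin{equation}\label{eq:cells}
\int\chi_k\,\rho(T)\dd x\leq2\ \ \text{for all cells},\qquad
\int_{x_k-d}^{x_k+d}\rho^\ell(T)\dd x\leq\frac{Ad}T\ \
\text{for all cuts and all }d>0 .
\end{equation}

\begin{proposition}\label{prop:crit}
There is $C_*$, independent of $h$, $T$ and $K$, with the following property.
If a solution $\psi\in C(\R;\Sigma)$ of \eqref{eq:h} satisfies
\eqref{eq:cells} and $\Ec<-C_*KT^{-q}$, then
$\liminf_{t\to\infty}\norm{\psi(t)}_{L^\infty}>0$.
\end{proposition}

\begin{proposition}\label{prop:weak}
If $f\in\cN_\delta$ and $f_n\rightharpoonup f$ weakly in $H^{0,1}$, then
$f_n\in\cN_\delta$ for all large $n$.
\end{proposition}

\subsection{Droplets from small data}

\begin{proposition}\label{prop:drop}
There is $c_0=c_0(q)>0$ such that the following holds for every sufficiently
large $T$. Given $s\geq1$ and $\varepsilon>0$, there are $h$, $K$ and a
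solution $\psi\in C(\R;\Sigma)$ of \eqref{eq:h} satisfying \eqref{eq:cells} and
\[
\Ec\leq-\tfrac14c_0KT^{-2q/(2+q)} .
\]
Moreover, for suitable $\Lambda$ and $t_0$, the function \eqref{eq:scale}
satisfies $\norm{u(0)}_{\Sigma^s}<\varepsilon$.
\end{proposition}

Since $2q/(2+q)<q$, this energy meets the criterion of Proposition
\ref{prop:crit} when $T$ is large.

\section{Preliminary virial estimates}\label{sec:prelim}

\subsection{The pseudoconformal energy}

For a solution $\psi\in C(\R;\Sigma)$ of \eqref{eq:h}, set
\[
j=h\operatorname{Im}(\bar\psi\psi_x),\quad M=\int\rho,\quad
U=\int\frac{\rho^{1+q}}{1+q},\quad
E=\frac{h^2}2\norm{\psi_x}_{L^2}^2-U,\quad \mathcal I=\frac12\int x^2\rho .
\]
The quantities $M$, $E$ and $\int j$ are conserved, and
\begin{equation}\label{eq:laws}
\rho_t+j_x=0,\qquad
j_t+\partial_x\Bigl(h^2\abs{\psi_x}^2-\frac{h^2}4\rho_{xx}
-\frac q{1+q}\rho^{1+q}\Bigr)=0 .
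\end{equation}
Hence
\begin{equation}\label{eq:virial}
\mathcal I''=2E+(2-q)U .
\end{equation}
It follows that the function
\begin{equation}\label{eq:pc}
\cE(t):=t^{-2}\Bigl(\mathcal I(0)-(2-q)\int_0^t\tau U(\tau)\dd\tau\Bigr)
\end{equation}
satisfies
\begin{equation}\label{eq:pc2}
\cE=E-(\mathcal I/t)'=\tfrac12\norm{(h\partial_x-\ii x/t)\psi}_{L^2}^2-U .
\end{equation}
For data in $H^{0,1}$ we take \eqref{eq:pc} as the definition of $\cE$.

\begin{lemma}\label{lem:equiv}
Let $\psi(0)\in H^{0,1}$. For $t>0$,
\begin{equation}\label{eq:Jbound}
U\geq-\cE,\qquad
\norm{(h\partial_x-\ii x/t)\psi}_{L^2}+\norm\psi_{L^\infty}^2\leq C(1+t^{-1}),
\end{equation}
with $C$ uniform on bounded sets of data. The following are equivalent:
\[
\liminf_{t\to\infty}\norm\psi_{L^\infty}>0;\qquad
\text{\eqref{eq:conc} for $\psi$};\qquad
\liminf_{t\to\infty}U>0;\qquad
\liminf_{t\to\infty}\frac1t\int_0^tU>0 .
\]
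They imply $\limsup_{t\to\infty}\cE<0$.
\end{lemma}

\begin{proof}
We have $h\abs{\partial_x\abs\psi}\leq\abs{(h\partial_x-\ii x/t)\psi}$,
$U\leq C\norm{\partial_x\abs\psi}_{L^2}^q$ and $\cE\leq Ct^{-2}$. Thus
\eqref{eq:pc2} gives \eqref{eq:Jbound} for data in $\Sigma$. Approximate a
general datum in $H^{0,1}$. The solutions converge in $L^2$ at each time and
obey \eqref{eq:Jbound}. So $U$ converges pointwise, dominated by
$C(1+t^{-q})$, and $\cE$ converges locally uniformly on $(0,\infty)$. This
proves \eqref{eq:Jbound}.

The first three conditions are equivalent because $\abs{\psi(t)}$ is bounded
in $H^1$ for $t\geq1$, and they imply the fourth. Assume the fourth. Since $U$
is bounded for $t\geq1$, there is $c>0$ with $\int_{ct}^tU\geq ct$ for large
$t$. Then \eqref{eq:pc} gives $\limsup\cE<0$, and $U\geq-\cE$ gives the third
condition.
\end{proof}

\subsection{The force across a cut}

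Let $\psi\in C(\R;\Sigma)$ and $\varphi=\eta*(\cdot)_+$. Define
\[
\Phi(t,x)=\int\ell\,\varphi\Bigl(\frac{x-x'}\ell\Bigr)\rho(t,x')\dd x',
\qquad \mu(t,x)=\int_{x-\ell}^{x+\ell}\rho(t,x')\dd x' .
\]
Then $\Phi_{xx}=\rho^\ell$, and
\begin{equation}\label{eq:second}
\Phi(t,x+3\ell)+\Phi(t,x-3\ell)-2\Phi(t,x)
=\int(3\ell-\abs{x'-x})_+\,\rho^\ell\dd x'\geq\ell\mu(t,x).
\end{equation}

\begin{lemma}\label{lem:cut}
Let $x(t)$ be affine. If $\mu=\mu(t,x(t))\leq B\ell/t$ at some time $t\geq1$,
then at that time
\[
\frac{\mathrm d^2}{\mathrm dt^2}\Phi(t,x(t))\geq-C_B\,t^{-q}\mu/\ell .
\]
The constant is independent of $h$, $\psi$ and the line.
\end{lemma}

\begin{proof}
Put $z=(x(t)-x')/\ell$. By \eqref{eq:laws}, the second derivative equals
\[
\int\Bigl\{\frac{\eta(z)}\ell
\Bigl[\abs{(h\partial_{x'}-\ii(\dot x-z\dot\ell))\psi}^2
-\frac{q\rho^{1+q}}{1+q}\Bigr]
-\frac{h^2\eta''(z)}{4\ell^3}\rho
+\ddot\ell\,(\varphi-z\varphi')\rho\Bigr\}\dd x' .
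\]
Every term is supported in $\abs z\leq1$. Let $D=\mu/\ell\leq B/t$; we may
assume $D>0$. Since $h^2/\ell^2=t^{-q}$ and
$\ell\abs{\ddot\ell}\leq t^{q-2}\leq t^{-q}$, the last two terms are
$O(Dt^{-q})$.

Define $\kappa\geq0$ by $\int\eta(z)(\partial_{x'}\abs\psi)^2=D\kappa/\ell$.
The first term is at least $Dt^{-q}\kappa$. The inequality
$\norm f_{L^\infty}^2\leq\norm f_{L^2}\norm{f'}_{L^2}$ gives
$\norm{\eta_0(z)\psi}_{L^\infty}^2\leq CD(1+\kappa^{1/2})$. As $q<1$,
\[
\frac1\ell\int\eta(z)\rho^{1+q}
\leq CD\norm{\eta_0(z)\psi}_{L^\infty}^{2q}
\leq C_BDt^{-q}(1+\kappa^{q/2}).
\]
Finally, $\kappa-C_B\kappa^{q/2}$ is bounded below.
\end{proof}

We combine this lemma with an elementary fact, which follows from the maximum
principle.
\begin{itemize}
\item[(C)] Let $g$ be continuous on an interval in $[1,\infty)$. Suppose that
at each interior point $t$ it is touched from below by a $C^2$ function whose
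second derivative at $t$ is at least $-Ct^{-1-q}$. Then
$g-\frac C{q(1-q)}t^{1-q}$ is convex.
\end{itemize}

\section{Persistence of concentration}\label{sec:persist}

\subsection{The cell criterion}

The idea is that the cells can hardly pull on each other. The second moment
therefore grows at least as if they moved freely. If $\Ec$ is negative, this
is more growth than the energy alone allows in \eqref{eq:virial}.

\begin{proof}[Proof of Proposition \ref{prop:crit}]
\emph{Step 1: one cut.} Let $M_k=\Phi_x(T,x_k)$ and $p_k=-\Phi_t(T,x_k)$. By
\eqref{eq:cells}, $\mu(T,x_k)\leq2A\ell/T$. Hence, at time $T$,
\begin{equation}\label{eq:pk}
M_k=\sum_{i\leq k}\int\chi_i\rho,\qquad
p_k=\sum_{i\leq k}\int\chi_ij+O(\dot\ell\mu)
=\sum_{i\leq k}\int\chi_ij+O(T^{-q}).
\end{equation}
Let $\Phi_k$ be the tangent plane of $\Phi$ at $(T,x_k)$. Fix $t>T$ and
$z\in\R$, and let $x(\tau)$ be affine with $x(T)=x_k$ and $x(t)=tz$. Set
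\[
g(\tau)=\max_{y\in\R}\Bigl[(\Phi-\Phi_k)(\tau,x(\tau)+\tau y)
-\frac A2\tau y^2\Bigr],\qquad T\leq\tau\leq t .
\]
By \eqref{eq:cells}, $g(T)=0$. The choice $y=0$ gives
$g(\tau)\geq o(\tau-T)$ as $\tau\downarrow T$. At a maximizer $y$, comparison
with $y\pm3\ell/\tau$ and \eqref{eq:second} give
$\mu(\tau,x(\tau)+\tau y)\leq9A\ell/\tau$. Freezing $y$ yields a function that
touches $g$ from below and to which Lemma \ref{lem:cut} applies. By (C),
$g(t)\geq-CT^{-q}t$.

Put $\Psi(y)=\Phi(t,ty)/t$. Since $\Phi_k(t,ty)/t=M_ky-p_k+O(1/t)$, we have
shown that
\begin{equation}\label{eq:reach}
\max_y\Bigl[\Psi(y)-M_ky-\frac A2(y-z)^2\Bigr]\geq-p_k-\epsilon
\qquad\text{for all }k,z,
\end{equation}
where $\epsilon=CT^{-q}+o(1)$ as $t\to\infty$, uniformly in $z$.

\emph{Step 2: mass coordinates.} Let $Y:(0,M)\to\R$ be the nondecreasing
quantile function of the measure $\Psi''\dd y=t\rho^\ell(t,ty)\dd y$, and let
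\[
\Gamma(m)=\int_0^mY=\sup_y\,(my-\Psi(y)).
\]
As $t\to\infty$,
\begin{equation}\label{eq:moments}
\Gamma(M)=\int j+o(1),\qquad \frac12\int_0^MY^2=\frac{\mathcal I(t)}{t^2}+o(1).
\end{equation}
Let $\widetilde\Psi-\frac A2y^2$ be the concave envelope of
$\Psi-\frac A2y^2$. Then $\widetilde\Psi\in C^1$. It agrees with $\Psi$ to
first order outside a union of disjoint bounded open intervals $J$, on which
$\widetilde\Psi''=A$. The intervals $I=\widetilde\Psi'(J)$ are disjoint, and
$Y$ oscillates by at most $\abs J=\abs I/A$ on $I$.

If $0<M_k<M$, choose $z$ with $\widetilde\Psi'(z)=M_k$. Then
$\Psi(y)\leq\widetilde\Psi(z)+M_k(y-z)+\frac A2(y-z)^2$, so \eqref{eq:reach}
gives $M_kz-\widetilde\Psi(z)\leq p_k+\epsilon$. If $z$ lies in no $J$, the
left side equals $\Gamma(M_k)$. Otherwise $M_k$ lies in some $I=(m_-,m_+)$, and
\[
\Gamma(m_\pm)=M_kz-\widetilde\Psi(z)+(m_\pm-M_k)z+\frac{(m_\pm-M_k)^2}{2A}.
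\]
Convexity of $\Gamma$ then gives
$\Gamma(M_k)\leq p_k+\epsilon+(M_k-m_-)(m_+-M_k)/(2A)$. If $M_k=0$ or $M_k=M$,
then $p_k=0$ or $p_k=\int j$, and $\Gamma(M_k)=p_k+o(1)$. Altogether,
\begin{equation}\label{eq:gamma}
\sum_k\Gamma(M_k)\leq\sum_kp_k+2K\epsilon+\frac1{2A}\sum_I\Delta_I,\qquad
\Delta_I:=\sum_{k:\,M_k\in I}(M_k-m_-)(m_+-M_k).
\end{equation}

\emph{Step 3: absorbing the last term.} Put $M_{-K-1}=0$ and $M_K=M$. Let
$Y_0=k$ on $(M_{k-1},M_k)$ and $e=Y-Y_0$. We claim that
\begin{equation}\label{eq:absorb}
\Delta_I\leq48\int_Ie^2 .
\end{equation}
Write $[f]=\abs{f(m)-f(m')}$, and integrate over $I\times I$. Then
\[
2\Delta_I=\iint[Y_0],\qquad \iint[e]^2\leq2\abs I\int_Ie^2 .
\]
If $\abs I\leq12$, then $[Y]\leq\frac12$. Since $[Y_0]$ is an integer,
$[Y_0]\leq4[e]^2$, and \eqref{eq:absorb} follows. If $\abs I>12$, we use that
each cell has mass at most $2$, so that $[Y_0]\geq\frac12\abs{m-m'}-1$. This
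gives $\Delta_I\geq\abs I^3/24\geq\iint[Y]$, and therefore
$\Delta_I\leq\iint[e]$. By Cauchy--Schwarz,
$\Delta_I^2\leq2\abs I^3\int_Ie^2\leq48\Delta_I\int_Ie^2$. The claim is proved.

Summation by parts gives
\[
\frac12\int Y^2=\frac12\int e^2+K\Gamma(M)-\sum_{-K\leq k<K}\Gamma(M_k)
-\frac12\int Y_0^2 .
\]
Insert \eqref{eq:pk} and \eqref{eq:moments}--\eqref{eq:absorb}, and recall
that $A=48$. We obtain
\[
\liminf_{t\to\infty}\frac{\mathcal I(t)}{t^2}
\geq\sum_k\int\chi_k\Bigl(kj-\frac{k^2}2\rho\Bigr)(T)\dd x-C_*KT^{-q}
=E-\Ec-C_*KT^{-q}>E .
\]
By \eqref{eq:virial}, $\mathcal I(t)/t^2\leq E+\frac{2-q}t\int_0^tU+o(1)$.
Lemma \ref{lem:equiv} concludes the proof.
\end{proof}

\subsection{Stability under weak convergence}

In this subsection $h=1$, and we identify $u$ with $\psi$ by \eqref{eq:scale}
with $\Lambda=1$ and $t_0=0$.

\begin{lemma}\label{lem:mono}
If $\psi(0)\in H^{0,1}$ has mass at most $M$, then for $d>0$ and
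$t\geq2T\geq2$,
\[
\frac1{t-T}\int_T^t\cE\leq\frac1T\int_T^{2T}\cE+Md^2+C_{M,d}T^{-q}.
\]
\end{lemma}

\begin{proof}
By approximation, assume $\psi(0)\in\Sigma$. For $\theta\in\R$, let
$f_\theta(y)=\frac12\operatorname{dist}(y,\theta+d\Z)^2$ and
$y_k=\theta+(k+\frac12)d$. Then $f_\theta''=1-d\sum_k\delta_{y_k}$. Put
\[
Q(t,\theta)=t\int f_\theta(x/t)\rho^\ell(t,x)\dd x\in[0,Md^2t/8].
\]
Weights that are affine in $(t,x)$ do not contribute to second time
derivatives. Also $\int x^2\rho^\ell-2\mathcal I$ is a constant multiple of
$\ell^2$. Hence \eqref{eq:pc2} gives
\[
Q_{tt}=-\cE'+O(Mt^{q-3})-d\sum_k\frac{\mathrm d^2}{\mathrm dt^2}\Phi(t,ty_k).
\]
Suppose $\theta$ minimizes $Q(t,\cdot)$. The second difference in $\theta$
with step $3\ell/t$ is then nonnegative, so by \eqref{eq:second}
\[
\sum_k\mu(t,ty_k)\leq\frac{9M\ell}{d\,t}.
\]
Lemma \ref{lem:cut} gives $Q_{tt}+\cE'\leq C_{M,d}t^{-1-q}$ there. By (C), the
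function $\min_\theta Q+\int_1^t\cE+C'_{M,d}t^{1-q}$ is concave. Compare its
difference quotients on $[T,t]$ and $[T,2T]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weak}]
Let $\psi_n$ and $\psi$ be the solutions. The bounds \eqref{eq:Jbound} hold
uniformly in $n$. Thus $\psi_n(t)$ is bounded in $H^1_{\rm loc}$ for $t>0$,
and the nonlinear term is $O(1+t^{-q})$ in $L^2$. By Arzel\`a--Ascoli, every
subsequence has a further subsequence that converges weakly in $L^2$ for all
$t\geq0$, and in $L^2_{\rm loc}$ for $t>0$. The limit obeys the same
$L^\infty$ bound and solves the Duhamel equation with datum $\psi(0)$. Since
$t^{-q}$ is integrable at zero, Gr\"onwall's inequality identifies it with
$\psi$. Fatou's lemma in \eqref{eq:pc} now gives
\[
\limsup_n\cE_n(t)\leq\cE(t)+Ct^{-2}.
\]

By Lemma \ref{lem:equiv}, $\cE(t)\leq-4c<0$ for large $t$. Let $M$ bound all
the masses. Choose $d$ with $Md^2\leq c$, and then choose $T$ large. For all
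large $n$, Lemma \ref{lem:mono} gives
$\frac1{t-T}\int_T^t\cE_n\leq-c$ for every $t\geq2T$. Since $U_n\geq-\cE_n$,
Lemma \ref{lem:equiv} shows that $f_n\in\cN_\delta$.
\end{proof}

\section{The approximate solution}\label{sec:approx}

For $\psi=\sqrt\rho\,\ee^{\ii S/h}$ with $\rho>0$ and $v=S_x$, equation
\eqref{eq:h} becomes
\begin{equation}\label{eq:madelung}
\rho_t+(\rho v)_x=0,\qquad
\mathsf r:=-S_t-\frac{v^2}2+\rho^q
+\frac{h^2}2\frac{(\sqrt\rho)_{xx}}{\sqrt\rho}=0 .
\end{equation}
If only the first equation holds, the left side of \eqref{eq:h} equals
$\mathsf r\psi$. In Lagrangian coordinates $x=X(t,m)$, with $\rho=1/X_m$ and
$v=X_t$, the first equation is automatic and
\begin{equation}\label{eq:lagr}
-\mathsf r_x=X_{tt}
-\partial_m\Bigl(\frac q{1+q}\rho^{1+q}+\frac{h^2}4\rho^2\rho_{mm}\Bigr).
\end{equation}

\subsection{An expanding lattice of droplets}

Let $n=1+2/q$ and
\[
b_0=c_0T^{-2/n}=c_0T^{-2q/(2+q)},
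\]
where $c_0=c_0(q)$ is small and $T$ is large. Choose
$a,b\in C_c^\infty(-1,1)$ with $0\leq a\leq1-b_0$ and $0\leq b\leq b_0$. We
require that $b=0$ wherever $a<\frac12$, and that $(a,b)=(1-b_0,b_0)$ on
$(-1,1)$ outside a set of measure $b_0$. Then
\begin{equation}\label{eq:ab}
\int_{-1}^1\Bigl(\frac{1-a(\xi)}{24}-b(\xi)\Bigr)\dd\xi\leq-b_0 .
\end{equation}
Let $\cF$ be the space of smooth functions of $(t,m,\xi)\in[0,T]\times\R^2$
that are $1$-periodic in $m$, vanish to infinite order at $t=0$, and vanish
for $\xi\notin\operatorname{supp}a$.

\begin{lemma}\label{lem:euler}
There is $Z_0\in\cF$ such that, for each $\xi$, the map $X=tm+Z_0$ has
$X_m>0$ on $(0,T]$ and makes \eqref{eq:lagr} vanish when $h=0$. Moreover:
\begin{itemize}
\item[(i)] $\inf tX_{mt}/X_m>2/3$;
\item[(ii)] for $k\in\Z$, $X(T,k+\frac12)=(k+\frac12)T$ and
$\abs{X(T,m)-(k+\frac12)T}\geq\frac T8\abs{m-k-\frac12}$;
\item[(iii)] at $t=T$,
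$\displaystyle\int_{-1/2}^{1/2}\Bigl(\frac{v^2}2-\frac{\rho^q}{1+q}\Bigr)\dd m
\leq\frac{1-a}{24}-b$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The potential.} We take $v\in\R$ and $r>0$ as independent variables,
with
\[
\rho=(qr^2/4)^{1/q},\qquad \varpi=\tfrac q2r\rho .
\]
Thus $\varpi$ is a multiple of $r^n$, $(1/\rho)'=-1/\varpi$, and
$(\frac q{1+q}\rho^{1+q})'=\varpi$. Let $G=c_n(v^2+r^2)^{-n/2}$, with $c_n$
chosen so that $\int G\dd v=1/\rho$. Define
\begin{equation}\label{eq:T}
\cT(v,r)=\frac{1-a}\rho+\sum_{k\in\Z}(aG-bG_{vv})(v-k,r).
\end{equation}
Each term solves $\operatorname{div}(\varpi\nabla\,\cdot)=0$ in $r>0$, and
hence so does $\cT$.

Define $R_*$ by $c_nR_*^{-n}=8T$, so that $R_*<\frac14$ for large $T$. If
$b=0$, let $\mathcal O$ be the half-plane $r>0$. If $b>0$, remove from it the
discs of radius $R_*$ about the points $(k,0)$. Put
\[
I_i=c_n\int\bigl((v-v')^2+r^2\bigr)^{-(n+i)/2}\dd\nu(v'),\qquad
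\nu=(1-a)\dd v'+a\sum_k\delta_k .
\]
Since $b\leq2ab_0\leq Cc_0aR_*^2$, the quadrupole terms are relatively small
in $\mathcal O$. There we have
\[
\cT=(1+O(c_0))I_0,\qquad -\cT_r=(1+O(c_0))\,nrI_2,\qquad
\abs{\nabla\cT}\leq(1+O(c_0))\,nI_1,
\]
and each summand of \eqref{eq:T} decreases in $r$. As $I_1^2\leq I_0I_2$,
\begin{equation}\label{eq:AB}
\frac{-2\cT\cT_r}{qr\abs{\nabla\cT}^2}\geq(1-Cc_0)\frac2{2+q}>\frac23
\end{equation}
for small $c_0$. On the boundary circles $\cT\geq2T$. Also $\cT\to\infty$ as
$r\to0$ in $\mathcal O$, and $\cT\to0$ as $r\to\infty$. Hence, for
$0<t\leq T$, the level set $\{\cT=t\}\cap\mathcal O$ is a smooth periodic graph
$r=r_t(v)$.

\emph{The flow.} Define $\cM$ by $\cM_v=-\varpi\cT_r$, $\cM_r=\varpi\cT_v$ and
$\cM(0,r)=0$. Since $\cT$ is even in $v$ with mean $1/\rho$, the function
$\cM-v$ is odd and periodic. In particular it vanishes for $v\in\frac12\Z$.
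Along a level curve,
\[
\mathrm d\cM/\mathrm dv=\varpi\abs{\nabla\cT}^2/\abs{\cT_r}>0 .
\]
So $(t,m)=(\cT,\cM)$ is a diffeomorphism from $\{r\geq r_T(v)\}$ onto
$(0,T]\times\R$, and it depends smoothly on $\xi$. Inverting its Jacobian gives
\[
v_t=\varpi r_m,\qquad r_t=-\varpi v_m,\qquad
v_m=\frac{-\cT_r}{\varpi\abs{\nabla\cT}^2}.
\]
The first two identities say that $v_t=\partial_m(\frac q{1+q}\rho^{1+q})$ and
$(1/\rho)_t=v_m$. By Poisson summation, $\cT-1/\rho$ and $\cM-v$ are
$O(r^{-\infty})$ as $r\to\infty$, with all derivatives. Therefore $v-m$ and
$1/\rho-t$ belong to $\cF$, and $X=\int_0^tv$ is the required solution. Since
$tX_{mt}/X_m=t\rho v_m$, assertion (i) is \eqref{eq:AB}.

\emph{The gaps.} The identity in (ii) holds because $v=m$ at half-integers.
For $\abs{v-\frac12}\leq\frac14$, the sum in \eqref{eq:T} is bounded
independently of $T$. On this part of the curve $\cT=T$ we thus have
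$(1-a)/\rho\geq T/2$, and
\[
X_m\geq\frac T2,\qquad
\frac{\mathrm dX}{\mathrm dv}\geq\frac\varpi\rho\abs{\cT_r}
\geq\frac{1-a}\rho\geq\frac T2 .
\]
Hence $X_m\geq T/2$ wherever $\abs{X-T/2}\leq T/8$. Together with
$X(T,m+1)=X(T,m)+T$, this proves (ii).

\emph{The energy.} The function
$Q=\frac{v^2}2-\frac{\rho^q}{1+q}=\frac{v^2}2-\frac{r^2}{2(n+1)}$ also solves
$\operatorname{div}(\varpi\nabla Q)=0$. So the field
$\varpi\bigl((\cT-T)\nabla Q-Q\nabla\cT\bigr)$ is divergence free. We integrate
over $\abs v<\frac12$, $\epsilon<r<r_T(v)$. The outward flux through the top
is $\int Q\dd m$. The outward flux through the sides is nonnegative, because
$\cT_v=0$ and $\cT\geq T$ there. On the bottom, the term containing $Q_r$
contributes $O(\epsilon^2)$. Since $-\varpi G_r$ is an approximate identity in
$v$, the upward flux through the bottom tends to
\[
(1-a)\int_{-1/2}^{1/2}\frac{v^2}2\dd v
+\Bigl\langle a\delta_{v=0}-b\delta_{v=0}'',\frac{v^2}2\Bigr\rangle
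=\frac{1-a}{24}-b .
\]
This proves (iii).
\end{proof}

\subsection{Higher-order corrections}

Let $\rho_0(t,m,\xi)$ be the density in Lemma \ref{lem:euler}. It is
comparable to $1/t$, with constants depending on $T$.

\begin{lemma}\label{lem:ell}
For each $f\in\cF$ there is $Z\in\cF$ with
$Z_{tt}+\partial_m(q\rho_0^{2+q}Z_m)=f$.
\end{lemma}

\begin{proof}
The mean in $m$ decouples, and we find it by integrating twice from $t=0$.
Assume then that $f$ has mean zero. Put
\[
e(\tau)=\int_0^\tau\!\!\int_0^1(Z_t^2+t^{-2-q}Z_m^2)\dd m\dd t .
\]
The Lax--Milgram lemma gives a solution in the completion, for the norm
$e(T)^{1/2}$, of the mean-zero test functions on $(0,T)\times\R/\Z$. It is
smooth in $\xi$ with values in that space, and it vanishes for
$\xi\notin\operatorname{supp}a$. By elliptic regularity it is smooth for
$0<t\leq T$. Test the equation with $Z$ times a squared cutoff in $t$, and use
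Poincar\'e's inequality in $m$. This gives
\[
e(\tau)\leq C\tau^{-2}\int_0^{2\tau}\!\!\int_0^1Z^2+O(\tau^\infty)
\leq C\tau^qe(2\tau)+O(\tau^\infty).
\]
Iteration yields $e(\tau)=O(\tau^\infty)$. Near $t=\tau$, the equation is
uniformly elliptic with uniformly smooth coefficients in the variables
$(t/\tau,\tau^{q/2}m)$. Interior estimates therefore lose only powers of
$\tau$, and all $(t,m)$-derivatives of $Z$ are $O(t^\infty)$. The
$\xi$-derivatives solve equations of the same form and are treated by
induction.
\end{proof}

We now fix the parameters. Given $T$ and $s$, choose an integer $N_0$ with
\begin{equation}\label{eq:N0}
N_0(1/q-1)\geq1/q+2s+2 .
\end{equation}
This is possible precisely because $\delta<0$. For $1/h$ a large integer, set
\[
\sigma=h^{N_0},\qquad t_0=\sigma^2,\qquad L=\frac1{h\sigma},\qquad K=2L .
\]
Note that $\sigma^{1-q}\leq h$. Let $N$ be a large integer, to be fixed in
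Section \ref{sec:exact}. Constants implicit in $\lesssim$ and $O(\cdot)$ may
depend on $q,T,s,N$, but not on $h$. \emph{Exponents $C$ in $h^{-C}$ never
depend on $N$.} The parameter $h$ is chosen last.

On $\abs m\leq L$ we take
\begin{equation}\label{eq:X}
X(t,m)=tm+\sum_{i=0}^Nh^iZ_i(t,m,m/L).
\end{equation}
Insert this in \eqref{eq:lagr}, where $\partial_m$ becomes
$\partial_m+h^{N_0+1}\partial_\xi$, and expand in $h$. The expression vanishes
for $X=tm$, and $X_m/t$ is bounded below. Hence all coefficients of the
expansion lie in $\cF$. The coefficient of $h^0$ is zero. For $i\geq1$, that of
$h^i$ is the operator of Lemma \ref{lem:ell} applied to $Z_i$, plus a term
determined by $Z_0,\dots,Z_{i-1}$. We can thus choose $Z_1,\dots,Z_N\in\cF$ so
that \eqref{eq:lagr} is $O(h^{N+1})$.

This defines $(\rho,v)$ for $\abs x\leq Lt$. Near $\abs x=Lt$ these fields
equal $(1/t,x/t)$.

\subsection{The tails}

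Let $g$ be smooth and nondecreasing, with $g=0$ on $(-\infty,0]$ and
$g(\zeta)=\zeta$ for $\zeta\geq1$. Put $\Theta_0(\zeta)=-g(\abs\zeta-1/h)$. We
look for
\[
\rho=t^{-1}\ee^{2\Theta(t,\zeta)},\qquad
S=\frac{x^2}{2t}+\frac t{\sigma^2}\,\omega(t,\zeta),\qquad
\zeta=\frac{\sigma x}t,
\]
with $\Theta(t_0)=\Theta_0$ and $\omega(t_0)=0$. Then \eqref{eq:madelung} reads
\begin{gather}
t\Theta_t+\omega_\zeta\Theta_\zeta+\tfrac12\omega_{\zeta\zeta}=0,
\label{eq:transport}\\
(t\omega)_t=B(\omega,\Theta):=-\tfrac12\omega_\zeta^2
+\sigma^2t^{-q}\ee^{2q\Theta}
+\frac{h^2\sigma^4}{2t^2}(\Theta_{\zeta\zeta}+\Theta_\zeta^2).\notag
\end{gather}
Start from $\omega^0=0$. Given $\omega^i$, let $\Theta^i$ solve
\eqref{eq:transport} exactly, and set
$\omega^{i+1}=t^{-1}\int_{t_0}^tB(\omega^i,\Theta^i)$. The weights
\[
w_1=\sigma^2t^{-q}+h^2\sigma^2t^{-1},\qquad
w_2=\sigma^2t^{-q}+h^2\sigma^4t^{-2}
\]
satisfy, on $[t_0,T]$,
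\[
w_2\leq w_1\leq2h^2,\qquad \int_{t_0}^Tw_1\frac{\mathrm dt}t\lesssim h^2,
\qquad w_1^2\leq2h^2w_2,\qquad \frac1t\int_{t_0}^tw_2\lesssim w_1 .
\]
All derivatives of $\Theta_0$ of positive order are bounded. Integration along
characteristics and induction on $i$ therefore give, in every norm
$C^l_b(\R_\zeta)$,
\begin{gather*}
\norm{\omega^{i+1}-\omega^i}\lesssim h^{2i}w_1,\qquad
\norm{\Theta^{i+1}-\Theta^i}\lesssim h^{2i+2},\\
\norm{B(\omega^{i+1},\Theta^{i+1})-B(\omega^i,\Theta^i)}\lesssim h^{2i+2}w_2 .
\end{gather*}
We use $(\omega^N,\Theta^N)$. The continuity equation holds exactly, and
$\mathsf r=O(\sigma^{-2}h^{2N})$ with all $\zeta$-derivatives. Moreover,
\begin{equation}\label{eq:tail}
\Theta=\Theta_0+O(h^2),\qquad tv_x=1+O(h^2),\qquad v(T,x)=x/T+O(\sigma).
\end{equation}
By induction, $\omega^i_\zeta=\Theta^i=0$ for $\abs\zeta\leq1/h$. So these
fields equal $(1/t,x/t)$ on $\abs x\leq Lt$.

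On that region we replace $(\rho,v)$ by the fields from \eqref{eq:X}. We
redefine $S$ by $S_x=v$, leaving it unchanged for $x\leq-Lt$. This changes
$\mathsf r_x$ by $O(h^{N+1})$ on $\abs x\leq Lt$ and not at all elsewhere.
Hence it changes $\mathsf r$ by $O(Lh^{N+1})$. Set
$\pa=\sqrt\rho\,\ee^{\ii S/h}$ on $[t_0,T]\times\R$.

\subsection{Properties of the approximate solution}

We denote the self-similar amplitude of a function $w$ by
\[
w^\sharp(t,y)=t^{1/2}\ee^{-\ii ty^2/(2h)}w(t,ty).
\]

\begin{lemma}\label{lem:app}
For small $h$, the function $\pa$ has the following properties.
\begin{itemize}
\item[(a)] $\rho_t+(\rho v)_x=0$, and the left side of \eqref{eq:h} equals
$\mathsf r\pa$, with $\mathsf r$ real and
$\abs{\mathsf r}+\abs{\mathsf r_x}\lesssim h^{N-C}$.
\item[(b)] $\abs{\pa^\sharp}\lesssim\min\{1,\ee^{-\sigma(\abs y-L)}\}$, and
$\abs{\partial_y^l\log\pa^\sharp}\lesssim h^{-1}$ for each $l\geq1$.
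\item[(c)] The expansion rate $\lambda:=tv_x$ satisfies
$\lambda_*\leq\lambda\lesssim1$, with $\lambda_*>2/3$ independent of $h$. There
is $\tau>0$, independent of $h$, such that $\abs{\lambda-1}\leq(1-q)/8$ outside
$\mathcal R=\{\tau\leq t\leq T,\ \abs x\leq Lt\}$. On $\mathcal R$, the function
$\log\rho$ and all its $(t,m)$-derivatives are $O(1)$.
\item[(d)] $\norm{\sigma\pa(t_0,\sigma\,\cdot)}_{\Sigma^s}\lesssim h^{-2s-1}$.
\item[(e)] There is $C_1$, independent of $N$, such that every $\psi$ with
$\norm{\psi(T)-\pa(T)}_{H^1}\leq h^{C_1}$ satisfies \eqref{eq:cells} and
$\Ec\leq-b_0L/2$.
\end{itemize}
\end{lemma}

\begin{proof}
Assertions (a)--(c) follow from the construction. For (c) we use Lemma
\ref{lem:euler}(i), \eqref{eq:tail}, and the flatness of the $Z_i$ at $t=0$.
By the same flatness,
\[
\sigma\pa(t_0,\sigma\zeta)
=\ee^{\Theta_0(\zeta)+\ii\zeta^2/(2h)}\bigl(1+O(h^\infty)\bigr)
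\]
with all derivatives. This function decays exponentially beyond
$\abs\zeta=1/h$, and each derivative costs at most a factor
$\langle\zeta\rangle/h$. This gives (d).

For (e), consider $\pa$ first. If $\abs k<L$, then within a bounded number of
cells from $kT$ the fields differ by $O(h)$ from those of Lemma
\ref{lem:euler} with $\xi=k/L$. Also $\ell(T)=O(h)$ and
\[
\abs{(h\partial_x-\ii k)\pa}^2=\rho(v-k)^2+O(h^2\rho).
\]
So this cell has mass $1+O(h)$, and energy at most
$(\frac{1-a}{24}-b)(k/L)+O(h)$. By \eqref{eq:tail}, the cells with
$L\leq\abs k<K$ have density at most $(1+o(1))/T$, and their total mass and
energy are $O(1/\sigma)=o(L)$. The two unbounded cells contribute
$O(h^\infty)$. Thus \eqref{eq:ab} gives $\Ec\leq-b_0L+o(L)$.

By Lemma \ref{lem:euler}(ii), the mass within distance $d\leq T$ of a cut is
at most $17d/T$. For $d\geq T$ the same bound follows from the mass bound on
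each interval $((k-\frac12)T,(k+\frac12)T)$. Finally, $K$ is a power of $1/h$.
If $C_1$ is large, replacing $\pa$ by $\psi$ therefore changes $\Ec$ and the
cell masses by $o(1)$, and
$\eta_\ell*\abs{\psi(T)}^2-\abs{\pa(T)}^2\to0$ uniformly.
\end{proof}

\section{Correction of the initial datum}\label{sec:exact}

In this section $\rho$ and $v$ are the fields of $\pa$. Let
$F(z)=\abs z^{2q}z$, with real derivative $F'$, and define
\[
\mathcal Lw=\ii hw_t+\tfrac{h^2}2w_{xx}+F'(\pa)w .
\]
We construct a right inverse of $\mathcal L$ with norm $O(h^{-C})$ by leaving
the initial value free.

\subsection{An observability inequality}

\begin{lemma}\label{lem:obs}
Let $N$ be large and $h$ small. If $w^\sharp\in C([t_0,T];H^1)$ and $w(T)=0$,
then
\[
\norm{w^\sharp}_{L^2H^1}\lesssim h^{-C}
\bigl(\norm{(\mathcal Lw)^\sharp}_{L^2H^1}+\norm{w^\sharp(t_0)}_{H^1}\bigr).
\]
\end{lemma}

\begin{proof}
By approximating the source, we may assume that $w$ is smooth and Schwartz in
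$x$. Write
\[
w=\pa(\alpha+\ii\beta),\qquad(\mathcal L-\mathsf r)w=\pa g,\qquad
g=g_1+\ii g_2 .
\]
With $D=\partial_t+v\partial_x$ and
$H=-\frac{h^2}{2\rho}\partial_x\rho\,\partial_x$, Lemma \ref{lem:app}(a) gives
\begin{equation}\label{eq:sys}
hD\alpha=H\beta+g_2,\qquad hD\beta=-H\alpha+2q\rho^q\alpha-g_1 .
\end{equation}
All space integrals in this proof are taken against $\rho\dd x=\mathrm dm$. In
this measure $H$ is symmetric and $\frac{\mathrm d}{\mathrm dt}\int f=\int Df$.
Set
\begin{gather*}
e_\alpha=\tfrac{h^2}2\alpha_x^2,\qquad e_\beta=\tfrac{h^2}2\beta_x^2,\qquad
e_0=2q\rho^q\alpha^2,\\
\cD^2=\iint(e_\alpha+e_\beta+e_0),\qquad
\mathsf g^2=\iint(\abs g^2+\abs{g_x}^2).
\end{gather*}
By \eqref{eq:sys},
$\frac h2\frac{\mathrm d}{\mathrm dt}\int(\alpha^2+\beta^2)
=\int(2q\rho^q\alpha\beta+\alpha g_2-\beta g_1)$. Integrating from $T$ gives
\begin{equation}\label{eq:L2}
\sup_t\Bigl(\int(\alpha^2+\beta^2)\Bigr)^{1/2}\lesssim h^{-C}(\cD+\mathsf g).
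\end{equation}

\emph{Step 1: a monotone quantity.} Let $\gamma=(1-\lambda)\chi(\lambda)$,
where $0\leq\chi\leq1$ is smooth, vanishes for $\abs{\lambda-1}\leq(1-q)/8$,
and equals one for $\abs{\lambda-1}\geq(1-q)/4$. Then $\gamma$ is supported in
$\mathcal R$, and $\gamma$, $D\gamma$, $\gamma_x$ are $O(1)$. Define
\[
\mathcal J=\int\bigl[t(e_\alpha+e_\beta-e_0)+h\gamma\alpha\beta\bigr].
\]
Using \eqref{eq:sys}, $D\rho=-\rho v_x$ and $[D,\partial_x]=-v_x\partial_x$, we
find
\begin{align*}
\mathcal J'={}&\int\bigl[(1-2\lambda-\gamma)e_\alpha
+(1-2\lambda+\gamma)e_\beta+(q\lambda-1+\gamma)e_0\bigr]\\
&+\int\Bigl[h(D\gamma)\alpha\beta
+\frac{h^2}2\gamma_x(\beta\beta_x-\alpha\alpha_x)\Bigr]\\
&+\int\Bigl[\frac{2t}h\bigl(g_2(H-2q\rho^q)\alpha-g_1H\beta\bigr)
+\gamma(g_2\beta-g_1\alpha)\Bigr].
\end{align*}
The three coefficients in the first line are affine in $\chi$. For $\chi=1$
they equal
\[
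-\lambda,\qquad2-3\lambda,\qquad-(1-q)\lambda,
\]
which are uniformly negative because $\lambda\geq\lambda_*>2/3$. For $\chi=0$
they are uniformly negative on $\abs{\lambda-1}\leq(1-q)/4$. So all three are
at most $-c<0$ everywhere.

Put $\phi=h\beta$. The time integral of the second line is
$O(\cD\norm\phi_{L^2(\mathcal R)}+h\cD^2)$. After an integration by parts and
\eqref{eq:L2}, that of the third line is
$O(h^{-C}\mathsf g(\cD+\mathsf g))$. Since $\mathcal J(T)=0$, we obtain
\begin{equation}\label{eq:D}
\cD\lesssim\abs{\mathcal J(t_0)}^{1/2}+h^{-C}\mathsf g
+\norm\phi_{L^2(\mathcal R)} .
\end{equation}

\emph{Step 2: the lower-order term.} We claim that for every $\epsilon>0$ there
is $C_\epsilon$ such that, for small $h$ and each Lagrangian box
$\mathcal B=(\tau,T)\times(k,k+1)$ with $-L\leq k<L$,
\begin{equation}\label{eq:uc}
\norm\phi_{L^2(\mathcal B)}
\leq\epsilon\norm{(\phi_m,\alpha,h\alpha_m)}_{L^2(\mathcal B)}
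+C_\epsilon h^{-1}\norm g_{L^2(\mathcal B)} .
\end{equation}
Suppose not. After translating the boxes, we get a sequence $h\to0$ with
$\norm\phi_{L^2}=1$, with $(\phi_m,\alpha,h\alpha_m)$ bounded in $L^2$, and
with $g/h\to0$ in $L^2$. By Lemma \ref{lem:app}(c), we may assume that $\rho$
converges smoothly to a positive function. System \eqref{eq:sys} reads
\[
\alpha_t=-\tfrac12(\rho^2\phi_m)_m+g_2/h,\qquad
\phi_t=2q\rho^q\alpha+\tfrac h2(\rho^2\,h\alpha_m)_m-g_1 .
\]
Thus $\phi$ is bounded in $L^2_tH^1_m$ and $\phi_t$ in $L^2_tH^{-1}_m$. By the
Aubin--Lions lemma, a subsequence of $\phi$ converges in $L^2(\mathcal B)$, to a
limit of norm one. Since $w(T)=0$, the equations persist when $\alpha,\phi,g$
are extended by zero to $T<t<T+1$. Extend the limiting $\rho$ smoothly and
positively. The limit $\phi$ then solves
\[
\partial_t\Bigl(\frac{\phi_t}{q\rho^q}\Bigr)+\partial_m(\rho^2\phi_m)=0
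\]
on a rectangle and vanishes for $t>T$. A solution of a second-order elliptic
equation with smooth real coefficients on a connected open set is zero if it
vanishes on an open subset \cite{Aronszajn}. This contradiction proves
\eqref{eq:uc}.

Square \eqref{eq:uc} and sum over $k$. For small $\epsilon$, the last term of
\eqref{eq:D} is absorbed. By Lemma \ref{lem:app}(b), the weighted $H^1$ norm
of a function $z$ and $\norm{(\pa z)^\sharp}_{H^1}$ are equivalent up to
factors $h^{-C}$. Hence \eqref{eq:L2} and \eqref{eq:D} give the lemma with
$\mathcal L-\mathsf r$ in place of $\mathcal L$. For large $N$, the term
$\mathsf rw$ is absorbed by Lemma \ref{lem:app}(a).
\end{proof}

\subsection{A right inverse with regular initial values}

Introduce the time $\theta=h(1/t_0-1/t)\in[0,\theta_1]$, where
$\theta_1\leq h/t_0$. Then $h^{-2}t^2(\mathcal Lw)^\sharp=\cP w^\sharp$, with
\[
\cP=\ii\partial_\theta+\tfrac12\partial_y^2+\cV,\qquad
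\cV w=h^{-2}t^{2-q}F'(\pa^\sharp)w=V_1w+V_2\bar w .
\]
Here $V_1$ is real, so $\cP$ is formally symmetric for the real $L^2$ product.
By Lemma \ref{lem:app}(b), each Schwartz seminorm of $V_1$ and $V_2$ in $y$ is
$O(h^{-C})$. The change of time alters norms only by factors $h^{-C}$. From now
on all functions are written in the variables $(\theta,y)$.

\begin{lemma}\label{lem:inv}
There is a real-linear map $f\mapsto z$ on $L^2L^2$ such that $\cP z=f$ and
\[
\norm z_{L^2L^2}+\norm{z(0)}_{\Sigma^s}\lesssim h^{-C}\norm f_{L^2L^2},\qquad
\norm z_{C\Sigma}\lesssim h^{-C}\norm f_{L^2\Sigma}.
\]
\end{lemma}

\begin{proof}
Let $\cG$ and $\cG_0$ be the inverses of
$\ii\partial_\theta+\frac12\partial_y^2$ with zero value at $\theta_1$ and at
$0$, respectively. We use the local smoothing estimate \cite{KPV}
\[
\sup_y\bigl\lVert\abs{\partial_y}^{1/2}\ee^{\ii\theta\partial_y^2/2}f
\bigr\rVert_{L^2_\theta}\leq C\norm f_{L^2}.
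\]
Together with Minkowski's inequality, it shows for each $l\geq0$ that
\begin{equation}\label{eq:smooth}
\norm{\langle y\rangle^2\cV\cG f}_{L^2H^{l+1/2}}
\lesssim h^{-C}\norm f_{L^2H^l},
\end{equation}
and likewise for $\cG_0$. On $[0,\theta_1]$, the free group has norm
$O(h^{-C})$ on $\Sigma$ and on $\Sigma^2$.

We first improve Lemma \ref{lem:obs}. Let $w\in CL^2$, $w(\theta_1)=0$ and
$\cP w=g\in L^2L^2$. Then $w=\cG g-\cG\cV w$. The function
$w'=(-\cG\cV)^5w$ satisfies
\[
w-w'=\sum_{i=0}^4(-\cG\cV)^i\cG g,\qquad \cP w'=(-\cV\cG)^5g .
\]
By \eqref{eq:smooth},
\[
\norm{w-w'}_{CL^2}+\norm{\cP w'}_{L^2H^1}\lesssim h^{-C}\norm g_{L^2L^2},\qquad
\norm{w'}_{C\Sigma^2}\lesssim h^{-C}\norm w_{L^2L^2}.
\]
Apply Lemma \ref{lem:obs} to $w'$, and use
\[
\norm{w'(0)}_\Sigma\leq\epsilon\norm{w'(0)}_{\Sigma^2}
+\epsilon^{-s-1}\norm{w'(0)}_{\Sigma^{-s}}
\]
with $\epsilon$ a large power of $h$. After absorption,
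\begin{equation}\label{eq:obs2}
\norm w_{L^2L^2}\lesssim h^{-C}
\bigl(\norm{\cP w}_{L^2L^2}+\norm{w(0)}_{\Sigma^{-s}}\bigr).
\end{equation}

Now let $f\in L^2L^2$. By \eqref{eq:obs2}, the functional
$(\cP w,w(0))\mapsto\langle f,w\rangle$ has norm
$O(h^{-C}\norm f_{L^2L^2})$ on a subspace of $L^2L^2\times\Sigma^{-s}$. The
Riesz theorem on the closure of this subspace gives $z\in L^2L^2$ and
$z_0\in\Sigma^s$, linear in $f$ and with the stated bounds, such that
\[
\langle f,w\rangle=\langle z,\cP w\rangle-\langle\ii z_0,w(0)\rangle
\quad\text{for all such }w .
\]
The solution of $\cP\tilde z=f$ with $\tilde z(0)=z_0$ satisfies the same
identity. Since $\cP w$ ranges over all of $L^2L^2$, we have $z=\tilde z$.

Finally, let $z^0=\ee^{\ii\theta\partial_y^2/2}z_0+\cG_0f$. Then
\[
z=\sum_{i=0}^2(-\cG_0\cV)^iz^0-\cG_0(\cV\cG_0)^2\cV z,
\]
and \eqref{eq:smooth} gives the bound in $C\Sigma$.
\end{proof}

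\subsection{The exact solution}

\begin{proof}[Proof of Proposition \ref{prop:drop}]
Write $\mathsf a=\pa^\sharp$. The function $\psi$ with
$\psi^\sharp=\mathsf a+w$ solves \eqref{eq:h} if and only if
\begin{equation}\label{eq:fix}
\cP w=-h^{-2}t^2\,\mathsf r\,\mathsf a-h^{-2}t^{2-q}\mathcal Q(w),\qquad
\mathcal Q(w)=F(\mathsf a+w)-F(\mathsf a)-F'(\mathsf a)w .
\end{equation}
Let $\nu=\min\{2q,1\}$, so that $F'$ is $\nu$-H\"older on bounded sets. For
bounded $\mathsf a\neq0$ and $w$ we also have
\[
\abs{\mathsf a}\,\abs{F'(\mathsf a+w)-F'(\mathsf a)-F''(\mathsf a)w}
\lesssim\abs w^{1+\nu}.
\]
This follows from Taylor's formula if $\abs w\leq\abs{\mathsf a}/2$, and by
bounding each term otherwise. Since
$\abs{\mathsf a_y}\lesssim h^{-1}\abs{\mathsf a}$, we obtain, on the unit ball
of $\Sigma$,
\[
\norm{\mathcal Q(w)}_\Sigma\lesssim h^{-1}\norm w_\Sigma^{1+\nu},\qquad
\norm{\mathcal Q(w)-\mathcal Q(\tilde w)}_{L^2}
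\lesssim(\norm w_\Sigma+\norm{\tilde w}_\Sigma)^\nu\norm{w-\tilde w}_{L^2}.
\]

Consider the ball $\norm w_{L^\infty\Sigma}\leq h^{N/2}$, which is complete in
the $L^2L^2$ metric. Apply the right inverse of Lemma \ref{lem:inv} to the
right side of \eqref{eq:fix}. The image has norm
$O(h^{N-C}+h^{(1+\nu)N/2-C})$ in $C\Sigma$, and its initial value obeys the same
bound in $\Sigma^s$. The Lipschitz constant is $O(h^{\nu N/2-C})$. Since $C$ is
independent of $N$, this is a contraction of the ball for large $N$ and small
$h$.

We obtain a solution $\psi\in C([t_0,T];\Sigma)$, which extends to all times.
Returning to the original variables costs fixed powers of $h$, so
\[
\norm{\psi(T)-\pa(T)}_{H^1}
+\norm{\sigma(\psi-\pa)(t_0,\sigma\,\cdot)}_{\Sigma^s}\lesssim h^{N/2-C}.
\]
Fix $N$ so large that Lemma \ref{lem:app}(e) applies. It gives \eqref{eq:cells}
and $\Ec\leq-b_0K/4$, as required.

Finally, take $\Lambda=\sqrt2\,\sigma/h$ in \eqref{eq:scale}, so that
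$u(0,x)=\Lambda^{1/q}\psi(t_0,\sigma x)$. By Lemma \ref{lem:app}(d) and
\eqref{eq:N0},
\[
\norm{u(0)}_{\Sigma^s}\lesssim\sigma^{1/q-1}h^{-1/q-2s-1}\leq h .
\]
This is less than $\varepsilon$ for small $h$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Fix $T$ so large that Proposition \ref{prop:drop} applies and
\[
\tfrac14c_0T^{-2q/(2+q)}>C_*T^{-q}.
\]
By Proposition \ref{prop:crit}, the solution $\psi$ of Proposition
\ref{prop:drop} has $\liminf\norm{\psi(t)}_{L^\infty}>0$. This property is
preserved by \eqref{eq:scale}. So $\cN_\delta$ contains a datum of
$\Sigma^s$ norm less than $\varepsilon$. Approximate it in $\Sigma^s$ by
functions in $C_c^\infty$. By Proposition \ref{prop:weak}, the approximants
eventually lie in $\cN_\delta$. Lemma \ref{lem:equiv} gives \eqref{eq:conc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
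Openness follows from Proposition \ref{prop:weak}, and \eqref{eq:conc} from
Lemma \ref{lem:equiv}. Let $f\in H^{0,s}$ and $\varepsilon>0$. By Theorem
\ref{thm:small}, there is $g\in\cN_\delta$ with
$\norm g_{H^{0,s}}<\varepsilon$. By the Riemann--Lebesgue lemma,
\[
\ee^{-\ii nx}f+g\rightharpoonup g\quad\text{weakly in }H^{0,1}
\quad\text{as }n\to\infty .
\]
Hence $\ee^{-\ii nx}f+g\in\cN_\delta$ for large $n$. The Galilean symmetry
$u\mapsto\ee^{\ii(nx-n^2t)}u(t,x-2nt)$ preserves $\cN_\delta$. Therefore
$f+\ee^{\ii nx}g\in\cN_\delta$, and this datum is within $\varepsilon$ of $f$
in $H^{0,s}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (i) combines Theorem \ref{thm:small} with the quoted decay estimate of
\cite{CL}. If \eqref{eq:ms} holds, then, up to $o(1)$, the mass in an interval
of length $2$ is the integral of $\abs W^2$ over an interval of length $1/t$.
This tends to zero uniformly in the position of the interval. Thus
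\eqref{eq:conc} fails, and the datum lies outside the open dense set
$\cN_\delta$.
\end{proof}

\end{document}
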